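\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{claim}{}[theorem]
\newcommand{\bC}{\mathbb C}
\newcommand{\bR}{\mathbb R}
\newcommand{\bP}{\mathbb P}
\newcommand{\bx}{\mathbf x}
\newcommand{\cC}{\mathcal C}
\newcommand{\cX}{\mathcal X}
\DeclareMathOperator{\si}{si}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\GF}{GF}

\title{The Densest $\bC$-Representable Matroids Excluding a Line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For all $\ell\ge2$ and $r\ge5$, we show that the cyclic Dowling geometry of order $\ell-1$ is the only largest simple rank-$r$ $\bC$-representable matroid with no $U_{2,\ell+2}$-minor. In rank four there is exactly one further example, and in rank three there are exactly two largest matroids once $\ell$ is large. These results come from a characterization of complex reflection arrangements. It settles a problem of de Borbon and Panov in every dimension at least three, and it answers a 1985 question of Hirzebruch on line arrangements up to finitely many exceptions.
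\end{abstract}

\maketitle

\section{Introduction}

A spanning set of pairwise non-parallel nonzero vectors in $\bC^r$ determines a simple rank-$r$ \emph{$\bC$-representable} matroid $M$. This matroid has a \emph{$U_{2,m}$-minor} if at least $m$ directions remain after some $r-2$ independent vectors of the set are factored out. Forbidding such a minor bounds the size $|M|$ in terms of $r$. This paper is about the matroids that attain the bound.

Let $b_1,\dots,b_r$ be the standard basis of $\bC^r$. The \emph{cyclic Dowling geometry} $Q_r(t)$ consists of these basis vectors and all $b_i-\zeta b_j$ with $i<j$ and $\zeta^t=1$. Deleting the basis vectors gives the \emph{jointless} geometry $Q^-_r(t)$. The matroid $Q_r(\ell-1)$ has no $U_{2,\ell+2}$-minor, and in large rank it is the best example \cite{GNW}.

\begin{theorem}[Geelen, Nelson, Walsh]\label{gnw}
Let $\ell\ge2$, and let $r$ be sufficiently large in terms of $\ell$. Every simple rank-$r$ $\bC$-representable matroid $M$ with no $U_{2,\ell+2}$-minor has $|M|\le(\ell-1)\binom r2+r$, with equality only for $M\cong Q_r(\ell-1)$.
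\end{theorem}

The rank required by their proof is at least doubly exponential in $\ell$. Dadush, Eisenbrand, Pinchasi, Rothvoss and Singer \cite{DEPRS} obtained the bound $O(\ell r^4)$ in all ranks, and Kroeker and Lund \cite{KL} recently found the exact one.

\begin{theorem}[Kroeker, Lund]\label{kl}
The inequality in Theorem~\ref{gnw} holds for all $r$.
\end{theorem}

Call a matroid \emph{$\ell$-extremal} if it attains this bound. Theorem~\ref{kl} does not identify the extremal matroids, and uniqueness can fail in small rank. As noted in \cite{KL}, every irreducible complex reflection group of rank three gives an example. So do the $40$ roots of the rank-four group $G_{32}$, which form the \emph{Witting configuration}. Our main result shows that the latter is the only exception above rank three.

\begin{theorem}\label{main}
Let $\ell\ge2$ and $r\ge4$. A rank-$r$ matroid $M$ is $\ell$-extremal if and only if either $M\cong Q_r(\ell-1)$, or $(r,\ell)=(4,7)$ and $M$ is the matroid of the Witting configuration.
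\end{theorem}

Thus Theorem~\ref{gnw} holds in full for all $r\ge5$, whatever the value of $\ell$, and $5$ cannot be lowered. In rank three we treat all but finitely many $\ell$.

\begin{theorem}\label{main3}
There is an integer $k_0$ such that, for each $\ell\ge k_0$, the $\ell$-extremal matroids of rank three are exactly $Q_3(\ell-1)$ and $Q^-_3(\ell)$.
\end{theorem}

\subsection*{Hirzebruch Matroids}
Kroeker and Lund deduce Theorem~\ref{kl} by showing that every simple rank-$r$ $\bC$-representable matroid of size $n$ has a point on at least $n+1-2n/r$ lines. Under a stability hypothesis this follows from earlier work of de Borbon and Panov \cite{dBP1,dBP2}. We call such a matroid a \emph{Hirzebruch matroid} if it is connected, $r\ge3$, and no point is on more than $n+1-2n/r$ lines.

The roots of any irreducible finite complex reflection group of rank at least three form a Hirzebruch matroid. Hirzebruch \cite{Hir} asked, in dual language, whether these are the only examples of rank three. Panov \cite{Pan} proved this for real arrangements; see also \cite{dB}. The corresponding problem in higher rank is raised in \cite{dBP1}. Theorems~\ref{main} and~\ref{main3} follow from the next result.

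\begin{theorem}\label{structure}
Let $M$ be a Hirzebruch matroid. If $r(M)\ge4$, or $|M|\le12$, or $|M|\ge3k_0$, then every complex representation of $M$ is projectively equivalent to the set of roots of an irreducible finite complex reflection group.
\end{theorem}

This falls short of a complete classification, since rank three with $5\le\ell<k_0$ remains open. Our value of $k_0$ is effective but enormous.

The starting point is the Hermitian normal form of \cite{dBP2}, which we recall in Section~\ref{prelims}. In Section~\ref{rigid} we prove that rank-three Hirzebruch matroids are rigid, and use this to determine their four-point lines. Sections~\ref{dowling} and~\ref{rank} together prove Theorem~\ref{structure}, and Section~\ref{proofs} contains the remaining proofs.

\section{Corollaries}

Theorem~\ref{structure} has two consequences for hyperplane arrangements. The first solves the problem of de Borbon and Panov above dimension two.

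\begin{corollary}\label{arr}
Let $d\ge3$, and consider an essential irreducible arrangement of $n$ hyperplanes in $\bC\bP^d$. If each hyperplane meets the others in exactly $n+1-2n/(d+1)$ subspaces of codimension two, then the arrangement is a reflection arrangement.
\end{corollary}

The second concerns Hirzebruch's original question.

\begin{corollary}\label{hir}
Consider the arrangements of $3k$ lines in $\bC\bP^2$, over all $k\ge1$, in which each line meets the others in exactly $k+1$ points. Up to projective equivalence, all but finitely many of them are reflection arrangements.
\end{corollary}

We can also make explicit the rank in another result of \cite{GNW}.

\begin{corollary}\label{fields}
Let $q$ be a prime power and $r\ge5$. Then $Q_r(q-1)$ is the unique largest simple rank-$r$ matroid representable over both $\GF(q)$ and $\bC$.
\end{corollary}

\section{Preliminaries}\label{prelims}

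Our matroid terminology follows \cite{Oxley}. \emph{Lines} and \emph{planes} are flats of rank two and three, and a line is \emph{long} if it has at least three points. Nothing in this section is new.

\subsection{Balanced Configurations}
A \emph{configuration} is a finite set $E$ of points of a complex projective space with a Hermitian inner product. We represent points by unit vectors and apply matroid terms to $E$. An arbitrary two-dimensional subspace is a \emph{projective line}; in rank three, its \emph{pole} is the point orthogonal to it.

Write $P_x$ for the orthogonal projection onto $x$, and put $s(x,y)=|\langle x,y\rangle|^2$. For $X\subseteq E$, let $S_X=\sum_{x\in X}P_x$, and let $\Pi_X$ be the orthogonal projection onto the span of $X$. We say that $E$ is \emph{balanced} if
\[
S_L=\tfrac12|L|\,\Pi_L\qquad\text{for every line $L$ of $E$.}
\]
This is called rank-two balanced in \cite{dBP2}; it is the equal-weight case of the Dunkl systems of \cite{CHL}. Every flat of a balanced configuration is balanced.

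The points $x$ of a projective line correspond to unit vectors $\bx\in\bR^3$, their \emph{Bloch vectors}, with $s(x,y)=\frac12(1+\bx\cdot\mathbf y)$. A line is balanced exactly when its Bloch vectors sum to zero. Hence a balanced two-point line is an orthogonal pair. Three collinear points have Bloch vectors summing to zero exactly when $s=\frac14$ for each pair.

\begin{lemma}\label{basic}
The components of a balanced configuration $E$ are mutually orthogonal. If $E$ is connected and $\kappa=|E|/r(E)$, then $S_E=\kappa\Pi_E$, and each $x\in E$ satisfies $\sum_{L\ni x}(|L|-2)=2\kappa-2$. In particular, $x$ is on exactly $|E|+1-2\kappa$ lines.
\end{lemma}

\begin{proof}
Points in different components span a two-point line, so they are orthogonal. Since $S_E=P_x+\sum_{L\ni x}(S_L-P_x)$, each $x\in E$ is an eigenvector of $S_E$ with eigenvalue $1+\sum_{L\ni x}(\frac12|L|-1)$. If $E$ is connected then these eigenvalues agree, and the trace shows that they equal $\kappa$. The last statement follows from $\sum_{L\ni x}(|L|-1)=|E|-1$.
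\end{proof}

It follows that each connected proper flat of a connected balanced configuration lies in a connected flat of rank one greater: add a point that is not orthogonal to it.

A connected balanced plane has $3k$ points for an integer $k\ge2$, which we call its \emph{index}. Each point $x$ is on $k+1$ lines, so no line has more than $k+1$ points, and
\begin{equation}\label{index}
\sum_{L\ni x}(|L|-3)=k-3.
\end{equation}

\subsection{Finding a Balanced Representation}
We use a standard consequence of the Kempf--Ness theorem \cite[Section 2.2]{dBP2}. Take $N$ nonzero vectors in $\bC^d$, with repetition allowed, and suppose that for $0<j<d$ each $j$-dimensional subspace contains fewer than $jN/d$ of them. Then there is an inner product for which the projections onto these vectors sum to $(N/d)I$.

The next proof combines the trace estimate of \cite{dBP2} with the contraction step of \cite{KL}.

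\begin{proposition}\label{balance}
Every rank-$r$ configuration $E$ of size $n$ has a point on at least $n+1-2n/r$ lines. If $E$ is connected and no point is on more, then $E$ is projectively equivalent to a balanced configuration.
\end{proposition}

\begin{proof}
Let $\delta(x)=\sum_{L\ni x}(|L|-2)$, so that $x$ is on $n-1-\delta(x)$ lines. Choose a proper flat $F$, possibly empty, that minimizes $\kappa=|E-F|/(r-r(F))$ and is maximal subject to this. Then $\kappa\le n/r$. The images of $X=E-F$ modulo the span of $F$ satisfy the hypothesis above, so the quotient has an inner product with $S_X=\kappa I$. We compute $s$ in this inner product.

Let $L$ be a line with $m=|L\cap X|\ge1$. We claim that
\[
\sum_{x,y\in L\cap X,\ x\ne y}s(x,y)\ge\tfrac12m(|L|-2).
\]
If $L$ has rank two in the quotient, then $m=|L|$ and the left side is $\tr(S_L^2)-m$. The claim then follows from Cauchy--Schwarz, with equality only if $L$ is balanced. Otherwise the left side is $m(m-1)$ and $|L|\le m+1$, so the claim holds, with equality only if $m=1$. Summing over $L$ and using $\tr(S_X^2)=\kappa|X|$ gives $\sum_{x\in X}\delta(x)\le(2\kappa-2)|X|$. This proves the first statement.

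Now suppose that $\delta(x)\ge2n/r-2$ for all $x$. Then $\kappa=n/r$ and equality holds for every $L$. If $F=\varnothing$, we are done. Otherwise each line meeting both $F$ and $X$ has two points, so deleting $F$ does not change $\delta$ on $X$. The first statement, applied to $X$, gives $|X|/r(X)\ge\kappa$. Thus $r(X)+r(F)\le r$, and $E$ is disconnected.
\end{proof}

\subsection{Reflection Groups}
A \emph{reflection with root $x$} is a map $I+(\zeta-1)P_x$, where $\zeta\ne1$ is a root of unity. It preserves each projective line through $x$, rotating the Bloch sphere about $\bx$ through the angle $\arg\zeta$. We write $\sigma_x$ for the reflection with $\zeta=-1$. It interchanges the other two points of any balanced three-point line through $x$.

We use the following facts about finite reflection groups; see \cite{LT} and \cite[Appendix C]{OT}. If such a group is generated by a set of reflections, then each of its roots is in the orbit of the root of a generator. Its set of roots is balanced, by Schur's lemma applied to each line. The sets $Q_r(t)$ and $Q_r^-(t)$, for $t\ge2$ and $r\ge3$, are the roots of $G(t,1,r)$ and $G(t,t,r)$, and $Q_r(1)$ is projectively equivalent to $A_r$. By the Shephard--Todd classification, every other irreducible set of roots of rank at least four comes from this table.
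\[
\begin{array}{l|cccccccccc}
\text{group}&F_4&G_{29}&H_4&G_{31}&G_{32}&G_{33}&G_{34}&E_6&E_7&E_8\\\hline
\text{rank}&4&4&4&4&4&5&6&6&7&8\\
\text{points}&24&40&60&60&40&45&126&36&63&120
\end{array}
\]
The long lines of $G_{33}$, $G_{34}$, $E_6$ and $E_8$ have three points, and those of $G_{32}$ have four. The group $G_{29}$ has a plane of type $B_3=Q_3(2)$.

\section{Exploiting Rigidity}\label{rigid}

In this section $M$ is the matroid of a connected balanced plane of index $k$. We show that its representations cannot be deformed. We then construct a flow that would deform them unless every four-point line is highly symmetric.

\subsection{Compactness}
The first lemma says that balanced representations cannot degenerate.

\begin{lemma}\label{compact}
The set of balanced representations $(x_e:e\in E(M))$ of $M$ by unit vectors of $\bC^3$ is compact.
\end{lemma}

\begin{proof}
Take a sequence of them converging to $(\bar x_e)$; we suppress its index. We must show that the limit represents $M$. Call $e$ and $f$ \emph{equivalent} if $\bar x_e$ and $\bar x_f$ are parallel, and adjust phases so that they are then equal. The balance equations pass to the limit, so the limit vectors of each line span a two-dimensional space.

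Call $C\subseteq E(M)$ \emph{closed} if its limit vectors span a two-dimensional space and $C$ contains every line through two inequivalent elements of $C$. We call those lines \emph{inner}. Every line is closed. So is the set of all elements whose limits lie in the span of two inequivalent limit vectors.

\begin{claim}\label{split}
A closed set $C$ that is not a line consists of two equivalence classes $U$ and $W$ of $C$, with orthogonal limits. Moreover, after possibly interchanging their names, $W$ has a partition into nonempty sets $W_1,W_2$ such that no inner line meets both.
\end{claim}

\begin{proof}
For distinct $e,f\in C$, write $e\sim f$ if the line through them is not inner. This defines a graph on $C$ whose edges join equivalent elements. With $\alpha_e=1+\sum(\frac12|L|-1)$, summed over the inner lines $L\ni e$, we have
\begin{equation}\label{eig}
S_Cx_e=\alpha_ex_e+\sum_{f\sim e}\langle x_e,x_f\rangle x_f .
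\end{equation}
Taking the inner product with $x_e$ and passing to the limit shows that
\[
\lambda_e:=\alpha_e+\deg(e)=\sum_{f\in C}s(\bar x_e,\bar x_f).
\]

Let $w$ be a unit eigenvector of $S_C$ for its least eigenvalue. This eigenvalue tends to zero. Since $C$ has rank three in $M$, the vector $(\langle x_e,w\rangle:e\in C)$ is nonzero, and along a subsequence its normalization converges to some $\delta\ne0$. Taking the inner product of \eqref{eig} with $w$ gives $\alpha_e\delta_e+\sum_{f\sim e}\delta_f=0$, that is,
\[
\sum_{f\sim e}(\delta_e-\delta_f)=\lambda_e\delta_e .
\]
Let $W$ be an equivalence class of $C$ on which $\delta$ is nonzero. On $W$ the number $\lambda_e$ is a constant $\lambda\ge|W|$, and it is an eigenvalue of the Laplacian of the graph on $W$. A Laplacian eigenvalue of a simple graph is at most the number of vertices, with equality only if the complement is disconnected. This gives $W_1$ and $W_2$. It also gives $\lambda=|W|$, so the limits of all elements of $U=C-W$ are orthogonal to that of $W$. They lie in a two-dimensional space with it, so $U$ is a single class.
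\end{proof}

In this situation each inner line has equally many elements in $U$ and in $W$, because it is balanced in the limit. Also, $U\cup W_1$ and $U\cup W_2$ are closed.

Suppose that distinct elements $e$ and $f$ are equivalent, and let $L$ be the line through them.

\begin{claim}\label{maxline}
No closed set properly contains $L$.
\end{claim}

\begin{proof}
Otherwise let $C$ be a minimal such set, and apply \ref{split}. The line $L$ is inner, so we may assume that $L\subseteq U\cup W_1$. By minimality $L=U\cup W_1$. Then $|U|=|W_1|\ge2$, since $L$ contains $e$ and $f$. Let $g\in W_2$. For each $u\in U$, the line through $g$ and $u$ is inner and meets $U\subseteq L$ only in $u$, so it has two points. Hence $x_g$ is orthogonal to all of $U$, and so to all of $L$, in every term of the sequence. But $g$ is equivalent to the elements of $W_1\subseteq L$, a contradiction.
\end{proof}

Let $g\notin L$. By \ref{maxline}, $\bar x_g$ is not in the span of the limits of $L$. The elements with limits in the span of $\bar x_e$ and $\bar x_g$ form a closed set. It contains $e$, $f$ and $g$, so it is not a line, and \ref{split} shows that $\bar x_g\perp\bar x_e$. By Lemma~\ref{basic},
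\[
k=\sum_{g\in E(M)}s(\bar x_e,\bar x_g)=\tfrac12|L|\le\tfrac12(k+1),
\]
which contradicts $k\ge2$.

So no two elements are equivalent. By \ref{split}, every closed set is a line. Therefore the limit has no new dependent triples, and it represents $M$.
\end{proof}

\begin{proposition}\label{finite}
Up to projective equivalence, $M$ has only finitely many complex representations.
\end{proposition}

\begin{proof}
Since $M$ is connected, it has four points in general position. Normalize each representation so that these form the standard projective frame. Which coordinates of a point vanish is then determined by $M$. Consider the ratio of two nonzero coordinates of one point. Its set of values over all representations is constructible in $\bC$ by Chevalley's theorem, so it is finite or cofinite. It is also compact, by Proposition~\ref{balance} and Lemma~\ref{compact}. Hence it is finite.
\end{proof}

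\subsection{Four-Point Lines}
Call a four-point line a \emph{square} or a \emph{tetrahedron} if its Bloch vectors are the vertices of a square or of a regular tetrahedron. On a square, the values of $s$ from any point to the others are $0,\frac12,\frac12$. On a tetrahedron they are all $\frac13$.

The flow below is that of a classical Heisenberg spin system. Its coefficients are suggested by the monodromy of the Dunkl connection of \cite{CHL}, but the proof does not use that connection.

\begin{proposition}\label{four}
Every four-point line of a connected balanced plane $E$ is a square or a tetrahedron.
\end{proposition}

\begin{proof}
Let $c_{xy}=\frac12\log(1-s(x,y))$ for distinct $x,y\in E$, and let $c_{xx}=0$. Keep these numbers fixed, and let the projections evolve in time by
\[
\dot P_x=i\Big[\sum_{y\in E}c_{xy}P_y,\,P_x\Big].
\]
Each $P_x$ remains an orthogonal projection of rank one. For a line $L$ of $E$ and $y\notin L$, let $d_y$ be the initial distance from the unit vector $y$ to the span of $L$. For $x\in L$, put
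\[
X_L=\sum_{y\notin L}(\log d_y)P_y,\qquad Y_{L,x}=\sum_{y\in L}c_{xy}P_y,\qquad Z_{L,x}=[S_L,P_x].
\]

\begin{claim}\label{flow}
At all times, $\dot P_x=i[X_L+Y_{L,x},P_x]$ for $x\in L$, and $\dot S_L=i[X_L,S_L]$.
\end{claim}

\begin{proof}
Let $L'\ne L$ be another line through $x$, and let $u$ be a unit vector orthogonal to $x$ in the initial span of $L'$. For $y\in L'-\{x\}$, the distance $d_y$ is $\sqrt{1-s(x,y)}$ times the distance from $u$ to the span of $L$. So $c_{xy}-\log d_y$ has a constant value $\gamma_{L'}$ on $L'-\{x\}$, and
\[
\dot P_x=i[X_L+Y_{L,x},P_x]+i\sum_{L'\ni x,\ L'\ne L}\gamma_{L'}Z_{L',x}.
\]
Write $\approx$ for equality up to terms that are linear in the matrices $Z$. Since $c_{xy}=c_{yx}$, summing over $x\in L$ gives $\dot S_L\approx i[X_L,S_L]$. The Jacobi identity now gives
\[
\dot Z_{L,x}\approx i[X_L,Z_{L,x}]+i[[S_L,Y_{L,x}],P_x]+i[Y_{L,x},Z_{L,x}]\approx0,
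\]
because $[S_L,Y_{L,x}]=\sum_{y\in L}c_{xy}Z_{L,y}$. So the matrices $Z$ satisfy a homogeneous linear differential equation. They vanish initially, and hence always.
\end{proof}

By \ref{flow}, each $S_L$ keeps its eigenvalues. So every line stays collinear and balanced, and for small times we have a path of representations of the same matroid. By Proposition~\ref{finite}, cross-ratios are constant along this path.

Let $L$ have Bloch vectors $\bx_1,\dots,\bx_4$. Conjugating by the unitary flow generated by $X_L$, we may drop $X_L$ from \ref{flow}. Then the span of $L$ is fixed, and
\[
\dot\bx_p=\sum_qc_{pq}\,\bx_p\times\bx_q .
\]
Since the four unit vectors sum to zero, opposite chords have equal length. In particular $c_{12}=c_{34}$, $c_{13}=c_{24}$ and $c_{14}=c_{23}$. The absolute values of the cross-ratios are thus the ratios of the numbers $|\bx_1-\bx_q|^2$ for $q=2,3,4$. These numbers sum to $8$, so all the products $\bx_p\cdot\bx_q$ are constant. Hence
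\[
0=\tfrac{d}{d\tau}(\bx_1\cdot\bx_2)=2(c_{14}-c_{13})\det(\bx_1,\bx_2,\bx_3).
\]
If the four vectors are not coplanar, then by symmetry all $c_{pq}$ with $p\ne q$ are equal, and $L$ is a tetrahedron. If they are coplanar, then they form two antipodal pairs, say $\bx_4=-\bx_1$ and $\bx_3=-\bx_2$. These relations persist, so
\[
0=\dot\bx_1+\dot\bx_4=2(c_{12}-c_{13})\,\bx_1\times\bx_2 .
\]
Thus $c_{12}=c_{13}$, and $L$ is a square.
\end{proof}

\section{Finding a Dowling Geometry}\label{dowling}

In this section $E$ is a connected balanced plane of index $k$. We give three conditions under which $E$ is $Q_3(k-1)$ or $Q_3^-(k)$ in suitable orthonormal coordinates.

\subsection{Triangles}
Two projective lines are \emph{perpendicular} if their poles are orthogonal. Three mutually perpendicular projective lines are the coordinate lines of an orthonormal basis $b_1,b_2,b_3$. We call them the \emph{sides} of a \emph{triangle} with \emph{vertices} $b_1,b_2,b_3$. The \emph{equator} of a side is the circle of points $b_i-\zeta b_j$ with $|\zeta|=1$.

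Points on different equators have $s=\frac14$. Conversely, if three points, one on each side, have $s=\frac14$ for each pair, then they lie on the equators. Indeed, the product of the three values of $s$ is a product of three numbers $p(1-p)$, where $p$ and $1-p$ are the squared moduli of the coordinates of one of the points.

\begin{lemma}\label{triangle}
If $E$ lies on the sides of a triangle and has a non-vertex point on each side, then $E$ is $Q_3(k-1)$ or $Q_3^-(k)$, with these vertices as the basis.
\end{lemma}

\begin{proof}
Non-vertex points on different sides are not orthogonal, so they span a long line. This line meets each side once, so it consists of one non-vertex point from each side. Hence all non-vertex points of $E$ are on the equators. Let $\Gamma_{ij}=\{\zeta: b_i-\zeta b_j\in E\}$ for $i<j$, and choose the phases of the $b_i$ so that all three sets contain $1$. If two of $\alpha\in\Gamma_{12}$, $\beta\in\Gamma_{23}$ and $\alpha\beta\in\Gamma_{13}$ hold, then so does the third. So the three sets are equal to one finite group, of order $t$ say. Since $S_E=kI$ is diagonal, $t\ge2$. The non-vertex points then contribute $tI$ to $S_E$, so $E$ contains all of the vertices or none.
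\end{proof}

The second condition is the presence of a line of the greatest possible length.

\begin{lemma}\label{longest}
If $k\ge3$ and $E$ has a line $L$ with $k+1$ points, then $E$ is $Q_3(k-1)$ and contains the pole of $L$.
\end{lemma}

\begin{proof}
Let $X=E-L$, so $|X|=2k-1$. Each point is on only $k+1$ lines, so every line meets $L$. Let $a(x)$ be the number of two-point lines through $x$. Put $\omega(L')=\max(|L'|-3,0)$ and $\Omega=\sum_{L'\ne L}\omega(L')$. By \eqref{index},
\[
\sum_{L'\ni y}\omega(L')=k-3+a(y)\quad(y\in X),\qquad
\sum_{L'\ni x,\ L'\ne L}\omega(L')=a(x)-1\quad(x\in L).
\]
Summing the second equation over $L$ gives $\sum_{y\in X}a(y)=\sum_{x\in L}a(x)=k+1+\Omega$. Note that $a(y)\le1$ for $y\in X$ unless $y$ is the pole $e$ of $L$.

Suppose that $e\notin E$. Then $\Omega\le k-2$. Some $y\in X$ has $a(y)=1$, so $\Omega\ge k-2$. Equality forces every $y\in X$ to have $a(y)=1$, and to lie on every line $L'\ne L$ with $\omega(L')>0$. Such a line exists because $k\ge3$, and it has $2k>k+1$ points. This is a contradiction, so $e\in E$.

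The lines through $e$ contribute $k-3+a(e)$ to $\Omega$. Hence $\sum_{y\in X-\{e\}}a(y)\ge2k-2$, and equality must hold. So each $y\in X-\{e\}$ has $a(y)=1$, and each $L'\ne L$ with $\omega(L')>0$ contains $e$. The line through $e$ and such a point $y$ therefore has $\omega=k-2$. We conclude that $E$ is the union of $L$ and two lines through $e$, that all three have $k+1$ points, and that no other line has more than three. The same argument applies to each of the three lines, so the pole of each is the intersection of the other two. Now Lemma~\ref{triangle} applies.
\end{proof}

\subsection{Large Planes}
The third condition is that $k$ is large. Proposition~\ref{four} will supply many pairs of points at a fixed angle. The next lemma describes the complete bipartite graphs of such pairs; it is an analogue of the description of Lenz configurations in the unit-distance problem.

\begin{lemma}\label{lenz}
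Let $c>0$, and let $A,B\subseteq\bC\bP^2$ satisfy $s(a,b)=c$ for all $a\in A$ and $b\in B$. If $|B|\ge7$, then $A$ is covered by six projective lines.
\end{lemma}

\begin{proof}
Let $\cX$ be the variety of $3\times3$ matrices of rank one and trace one. Its points are $u\phi/\phi(u)$, for a vector $u$ and a covector $\phi$. It is an affine part of the Segre variety $\bP^2\times\bP^2$, which has degree six. For $Y\subseteq\cX$, let
\[
Y^\circ=\{Q\in\cX:\tr(QR)=c\text{ for all }R\in Y\}.
\]
This is a linear section of $\cX$, so by B\'ezout's theorem it has at most six irreducible components. Identifying $x$ with $P_x$, we have $A\subseteq B^\circ$ and $B\subseteq B^{\circ\circ}$. Hence $B^{\circ\circ}$ contains an irreducible curve. Parametrize it as $v\psi/\psi(v)$, where $v$ and $\psi$ are morphisms from a smooth projective curve $\Gamma$ to the plane and to its dual.

Suppose that $v$ is nonconstant. Each $u\phi/\phi(u)\in B^\circ$ satisfies $\phi(v)\psi(u)=c\,\phi(u)\psi(v)$ on $\Gamma$. So $\phi(v)$ is a nonzero section whose zero divisor is bounded by that of $\psi(v)$. Up to scalars, there are therefore only finitely many possibilities for the restriction of $\phi$ to the span of $v(\Gamma)$, and this restriction is constant on each component of $B^\circ$. The span has dimension at least two, so all the covectors $\phi$ on one component vanish at a common nonzero vector. For the point $P_a$ we have $\phi=\langle\cdot,a\rangle$, so the points of $A$ in that component are collinear. If instead $\psi$ is nonconstant, the same argument applies to $u$.
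\end{proof}

\begin{proposition}\label{large}
There is an integer $k_0$ such that, if $k\ge k_0$, then $E$ is $Q_3(k-1)$ or $Q_3^-(k)$.
\end{proposition}

\begin{proof}
All asymptotic notation is as $k\to\infty$, uniformly in $E$. Let $p(x)$ be the number of points of $E$ orthogonal to $x$. Let $b(x)$ and $q(x)$ be the numbers of three-point lines and of tetrahedra through $x$. By \eqref{index}, $\sum_{L\ni x}(5-|L|)=k+5$. Each two-point line or square through $x$ contains a point orthogonal to $x$. So Proposition~\ref{four} gives
\begin{equation}\label{many}
3p(x)+2b(x)+q(x)\ge k+|\Lambda\cap E|
\end{equation}
for every projective line $\Lambda$ through $x$.

Two points have only one common orthogonal point, so $\sum_x\binom{p(x)}2\le\binom{3k}2$. Hence all but $o(k)$ points have $p(x)\le k^{2/3}$; call these \emph{typical}. By \eqref{many}, each typical $x$ has $s(x,y)\in\{\frac14,\frac13\}$ for at least $k/2$ points $y$.

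\begin{claim}
The typical points are covered by a set $\cC$ of $O(\log k)$ projective lines.
\end{claim}

\begin{proof}
Let $Y$ be a nonempty set of typical points. For some $c\in\{\frac14,\frac13\}$, at least half of the points $x\in Y$ have $s(x,y)=c$ for at least $k/4$ points $y$. Averaging over the seven-element subsets $B$ of $E$, we find one such $B$ and a set $A\subseteq Y$ with $s=c$ on $A\times B$ and $|A|\ge\eta|Y|$, for an absolute constant $\eta>0$. By Lemma~\ref{lenz}, some projective line contains at least $\eta|Y|/6$ points of $Y$. Remove these points and repeat.
\end{proof}

Call a three-point line \emph{regular} if its points lie on the three equators of a triangle with sides in $\cC$.

\begin{claim}\label{regular}
There are $o(k^2)$ tetrahedra and $o(k^2)$ irregular three-point lines.
\end{claim}

\begin{proof}
Let $\Lambda,\Lambda'\in\cC$ be non-perpendicular, and possibly equal. Let $c\in\{\frac14,\frac13\}$. For $y\in\Lambda'$, the points $x\in\Lambda$ with $s(x,y)=c$ lie on a circle of the Bloch sphere, whose axis is given by the projection of $y$ to $\Lambda$. This projection is injective on $\Lambda'$. So among any three points $y$, two give circles with different axes, and these share at most two points. The bipartite graph of pairs in $\Lambda\times\Lambda'$ with $s=c$ therefore has no $K_{3,3}$. By the K\H{o}v\'ari--S\'os--Tur\'an theorem \cite{KST}, it has $O(k^{5/3})$ edges between points of $E$.

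Assign each typical point to a member of $\cC$ containing it. Only $o(k^2)$ lines contain a point that is not typical. By the previous paragraph, only $o(k^2)$ three-point lines and tetrahedra have two points assigned to non-perpendicular members of $\cC$. Each remaining three-point line is regular. No tetrahedron remains, since no four projective lines are mutually perpendicular.
\end{proof}

An equator determines its triangle, and two distinct equators share at most two points. There are $O(\log^3k)$ triangles with sides in $\cC$, so only $o(k)$ points lie on more than one of their equators. By \ref{regular}, all but $o(k)$ points are therefore \emph{good}, in the following sense: they are typical, they lie on at most one of these equators, and they lie on only $o(k)$ tetrahedra and irregular three-point lines.

By \eqref{many}, a good point $x$ is on a regular line. Let $A_1,A_2,A_3$ be the sets of points of $E$ on the equators of its triangle, with $x\in A_1$. Every regular line through $x$ meets $A_2$ and $A_3$, so \eqref{many} gives
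\[
2\min(|A_2|,|A_3|)\ge k+|A_1|-o(k).
\]
In particular $A_2$ and $A_3$ also contain good points, so we may assume that $A_1$ is the largest of the three sets. It follows that $|A_i|\ge k-o(k)$ for each $i$.

Suppose that some $y\in E$ is on no side of this triangle. Each of the $k+1$ lines through $y$ contains at most one point of each $A_i$, so $k-o(k)$ of them meet all three sets. Such a line contains three points whose Bloch vectors sum to zero. It also contains $y$ and is balanced, so it has at least five points. Thus $3k-1\ge4k-o(k)$, a contradiction. So $E$ lies on the triangle, and Lemma~\ref{triangle} completes the proof.
\end{proof}

\section{Exploiting Rank}\label{rank}

In this section we show that a fourth dimension severely restricts the planes of a balanced configuration. We then construct a reflection at every point.

\subsection{The Planes Through a Line}
Let $E$ be a connected balanced configuration of rank four, and let $L$ be a line with $m\ge3$ points. Each disconnected plane containing $L$ consists of $L$ and one point orthogonal to $L$. Let $u$ be the number of these planes, and let $k_1,\dots,k_v$ be the indices of the connected planes containing $L$. Apply $S_E=S_L+\sum_{F\supset L}(S_F-S_L)$ to a point of $L$, where $F$ runs over planes, and also count points. By Lemma~\ref{basic}, this gives
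\begin{equation}\label{count}
\tfrac12|E|=m+\sum_i(2k_i-m),\qquad |E|=m+u+\sum_i(3k_i-m).
\end{equation}
Eliminating $|E|$ yields
\begin{equation}\label{u}
u=m+\sum_i(k_i-m).
\end{equation}

\begin{lemma}\label{key}
Let $F$ be a connected plane of index $k$ in a connected balanced configuration of rank at least four. Then each line of $F$ with at least four points has $k$ or $k+1$ points.
\end{lemma}

\begin{proof}
We may pass to a connected rank-four flat $E$ containing $F$. Let $L$ be a line of $F$ with $m\ge4$ points, and use the notation above. Each $k_i$ is at least $m-1$. Let $w$ be the number of $i$ with $k_i=m-1$, and let $L^\perp$ be the set of points of $E$ orthogonal to $L$. By Lemma~\ref{longest}, each of these $w$ planes contains a point of $L^\perp$. So \eqref{u} gives
\[
|L^\perp|\ge u+w=m+\sum_i\max(k_i-m,0).
\]
In particular, $L^\perp$ is a line with at least four points, and $(L^\perp)^\perp=L$. The same inequality for $L^\perp$ gives $m\ge|L^\perp|$. Hence $k_i\le m$ for all $i$.
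\end{proof}

\subsection{Finding Reflections}
For a point $x$ on a long line $L$, the reflections with root $x$ that preserve $L$ form, together with the identity, a finite cyclic group. Write $o(x,L)$ for its order. This is $2$ for a three-point line or a square, and $3$ for a tetrahedron.

\begin{lemma}\label{orders}
Let $F$ be a connected balanced plane of index $k$ in which each line with at least four points has $k$ or $k+1$ points. For each $x\in F$, the numbers $o(x,L)$, over the long lines $L\ni x$, are either all even, or all equal and greater than one.
\end{lemma}

\begin{proof}
This is clear if no line has more than three points. If some line has $k+1\ge4$ points, then $F=Q_3(k-1)$ by Lemma~\ref{longest}. Each basis vector is then on exactly two long lines, which are interchanged by a symmetry fixing it, and it has $o\ge k-1$ on both. For every other point $x$, the reflection $\sigma_x$ preserves $F$.

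So we may assume that $k\ge4$ and that each line has $2$, $3$ or $k$ points. Call the $k$-point lines \emph{heavy}. Suppose that $x$ is on $j(x)$ heavy lines, $a(x)$ two-point lines and $b(x)$ three-point lines. By \eqref{index},
\begin{equation}\label{jab}
j(x)\ge1,\qquad a(x)=(j(x)-1)(k-3),\qquad j(x)+a(x)+b(x)=k+1.
\end{equation}

\begin{claim}
The lemma holds if $k=4$.
\end{claim}

\begin{proof}
By Proposition~\ref{four}, it suffices to show that no square or three-point line meets a tetrahedron $L$. Let $y\in F-L$, and put $\alpha_y=\|\Pi_Ly\|^2$. The four numbers $s(x,y)$ with $x\in L$ have the form $\frac12\alpha_y(1+\mathbf u\cdot\bx)$ for a unit vector $\mathbf u$. Their sum is therefore $2\alpha_y$, and the sum of their squares is $\frac43\alpha_y^2$. So the integers $z_x=12s(x,y)$ lie in $\{0,3,4,6\}$ and satisfy $3\sum z_x^2=(\sum z_x)^2$. Since $3$ divides $\sum z_x$, the value $4$ occurs three times or not at all. It follows quickly that the four numbers $s(x,y)$ are $0,c,c,c$ for some $c=c_y$, and so $\alpha_y=\frac32c_y$.

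Suppose that a square meets $L$ at $x$. Let $y$ and $y'$ be points of the square with $s(x,y)=\frac12$ and $s(x,y')=0$. Then $\alpha_y=\frac34$ and $\alpha_y=\frac12+\frac12\alpha_{y'}$. Hence $\alpha_{y'}=\frac12$ and $c_{y'}=\frac13$. So $y'$ is on three tetrahedra and a square. But \eqref{jab} gives $b=6-2j$, so $j(y')\le3$, a contradiction.

If a three-point line meets $L$, then some $y$ has $c_y=\frac14$. So $b(y)\ge3$, which forces $j(y)=1$ and $a(y)=0$. The line joining $y$ to its orthogonal point on $L$ is then a square, which we have excluded.
\end{proof}

Now let $k\ge5$. We show that each $\sigma_x$ preserves $F$. It certainly permutes the set $Y_x$ of points on no heavy line through $x$. By \eqref{jab}, $j\le2$ everywhere, and every two-point line lies in the set $T$ of points with $j=2$. If there are $N$ heavy lines, then
\[
|T|=k(N-3)\le\min\Big(3k,\binom N2\Big).
\]
So $N\in\{3,4,5,6\}$. If $N\ge5$, then $k=5$ and every two heavy lines meet.

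If $N=3$, then the heavy lines partition $F$, and every other line has one point on each. So $\sigma_x$ interchanges the two heavy lines that avoid $x$. Each point of the remaining heavy line is the third point of a line joining those two, and the third point of a balanced three-point line is determined by the other two. Hence $\sigma_x$ preserves $F$.

If $N=4$, then each point of $T$ shares a heavy line with all but at most one of the other points of $T$. This contradicts $a=k-3\ge2$.

If $N=5$, then each heavy line has exactly one point outside $T$. Let $x$ be such a point. Each heavy line avoiding $x$ has four points in $Y_x$, and $\sigma_x$ maps them into a heavy line. So $\sigma_x$ permutes the spans of the heavy lines. It therefore preserves $T$, and it permutes the four other points outside $T$. The three-point lines thus form a Steiner triple system on the five points outside $T$, which is impossible.

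If $N=6$, identify the points with the edges of $K_6$, so that the heavy lines are the stars. Each three-point line is then a perfect matching. Let $x=12$, so that $Y_x$ is the edge set of the $K_4$ on $\{3,4,5,6\}$. As $a(x)=b(x)=2$, the reflection $\sigma_x$ interchanges the two edges in each of two perfect matchings of this $K_4$, and fixes the edges of the third. This is the action of a double transposition of $\{3,4,5,6\}$. Hence $\sigma_x$ permutes the spans of the six stars, and so it preserves $F$.
\end{proof}

\subsection{The Proof}
We can now prove the structure theorem.

\begin{proof}[Proof of Theorem~\ref{structure}]
By Proposition~\ref{balance}, we may assume that the representation is a balanced configuration $E$. If $r(E)=3$ and $|E|\ge3k_0$, apply Proposition~\ref{large}. Otherwise every connected plane of $E$ satisfies the hypothesis of Lemma~\ref{orders}. This follows from Lemma~\ref{key} if $r(E)\ge4$, and it is automatic for a plane of index at most four.

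Let $x\in E$. Each long line through $x$ lies in a connected plane, and so do any two of them. By Lemma~\ref{orders}, the numbers $o(x,L)$ over all long lines $L\ni x$ have a common divisor $d>1$. A reflection of order $d$ with root $x$ preserves all these lines. It also preserves the two-point lines through $x$, so it preserves $E$.

Choose one such reflection for each $x$, and let $W$ be the group that they generate. Since $E$ is connected, $W$ is irreducible, and an element of $W$ fixing every point of $E$ is a scalar. The determinants of the elements of $W$ lie in a finite group, so $W$ is finite. Every root of $W$ is in the orbit of a point of $E$. Hence $E$ is exactly the set of roots of $W$.
\end{proof}

\section{Proofs}\label{proofs}

In this section we derive the remaining results from Theorem~\ref{structure}. Put $t=\ell-1$ and $f(r)=t\binom r2+r$. For $n=f(r)$ we have $n+1-2n/r=f(r-1)$. Thus Theorem~\ref{kl} follows from Proposition~\ref{balance} by induction on $r$, as in \cite{KL}.

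\begin{lemma}\label{extremal}
An $\ell$-extremal matroid $M$ of rank $r\ge3$ is a Hirzebruch matroid, and $\si(M/e)$ is $\ell$-extremal for each $e$. Conversely, every rank-three Hirzebruch matroid with $3\ell$ points is $\ell$-extremal.
\end{lemma}

\begin{proof}
Since $f(a)+f(b)<f(a+b)$ for $a,b\ge1$, Theorem~\ref{kl} shows that $M$ is connected. The number of lines through $e$ is $|\si(M/e)|\le f(r-1)$, so $M$ is a Hirzebruch matroid. By Proposition~\ref{balance} and Lemma~\ref{basic}, equality holds for each $e$. For the converse, $f(3)=3\ell$, and contracting any point leaves at most $\ell+1$ points.
\end{proof}

Theorem~\ref{main3} is immediate from this lemma and Propositions~\ref{balance} and~\ref{large}.

\begin{proof}[Proof of Theorem~\ref{main}]
We use induction on $r$. Let $M$ be $\ell$-extremal. By Lemma~\ref{extremal} and Theorem~\ref{structure}, $M$ is the matroid of the roots of an irreducible reflection group. If $M\cong Q_r(t')$, then $t'=t$. If $M\cong Q^-_r(t')$, then $(t'-t)(r-1)=2$, which is impossible for $r\ge4$. Otherwise the group is in the table of Section~\ref{prelims}. Since $t=(|M|-r)/\binom r2$ is an integer, it is one of
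\[
G_{29},\ G_{32}\ (t=6),\qquad G_{33},\ E_8\ (t=4),\qquad G_{34}\ (t=8),\qquad E_6\ (t=2).
\]

In the last four cases $r\ge5$, and no line has more than three points. By induction, $\si(M/e)\cong Q_{r-1}(t)$, which has a line with $t+2$ points. So $e$ is on $t+2\ge4$ lines of some plane. This plane must be connected, with index $t+1$. By \eqref{index}, $t=2$ and the plane has no two-point line. That leaves only $E_6$, where such a plane would contradict the Sylvester--Gallai theorem.

It remains to consider $G_{29}$ and $G_{32}$, with $40$ points in rank four. Either is $7$-extremal exactly when each of its lines is in at most eight planes, and in that case each line is in exactly eight, by Lemma~\ref{extremal}. Let $L$ be a four-point line. By Lemma~\ref{key}, the connected planes containing $L$ have index three or four; say that $w$ have index three. By \eqref{count} and \eqref{u}, $L$ is in exactly $8-w/2$ planes. The plane $B_3$ of $G_{29}$ has index three and contains a four-point line, so $G_{29}$ is not extremal.

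That $G_{32}$ is extremal is known \cite{KL}; we check it for completeness. It has no three-point line, so Lemmas~\ref{longest} and~\ref{key} show that all its connected planes have index four. Hence each long line is in eight planes. Each point is on nine long lines, and on three within each connected plane containing it. Suppose that a two-point line $\{x,y\}$ is in $v$ connected planes. It is then in $2(9-3v)$ planes consisting of a long line and a point. The remaining $38-10v-6(9-3v)=8v-16$ points are orthogonal to $x$ and $y$, so they are collinear and number at most four. Thus $v=2$, and $\{x,y\}$ is in eight planes.

Finally, $Q_r(t)$ is $\ell$-extremal for every $r$ \cite{GNW}.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{arr}--\ref{fields}]
Corollary~\ref{arr} is Theorem~\ref{structure} applied to the linear forms defining the hyperplanes. In Corollary~\ref{hir}, the forms give a rank-three Hirzebruch matroid whenever $k\ge2$, since the arrangement is neither a pencil nor a near-pencil. Theorem~\ref{structure} handles $k\ge k_0$. There are finitely many matroids with $k<k_0$, and each has finitely many representations by Propositions~\ref{balance} and~\ref{finite}. Corollary~\ref{fields} follows from Theorems~\ref{kl} and~\ref{main}, because $Q_r(q-1)$ is $\GF(q)$-representable and $U_{2,q+2}$ is not.
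\end{proof}

We end with the statement that we were unable to prove. By Lemma~\ref{extremal}, it is the matroid form of a positive answer to Hirzebruch's question.

\begin{conjecture}
For each $\ell\ge3$, the $\ell$-extremal matroids of rank three are $Q_3(\ell-1)$ and $Q_3^-(\ell)$, together with the matroids of $G_{25}$, $H_3$, $G_{24}$, $G_{26}$ and $G_{27}$ for $\ell=4,5,7,7$ and $15$ respectively.
\end{conjecture}

Theorem~\ref{structure} proves this for $\ell\le4$ and for $\ell\ge k_0$. If the conjecture is true, then the least valid threshold in Theorem~\ref{main3} is $16$.

\begin{thebibliography}{99}

\bibitem{CHL} W. Couwenberg, G. Heckman and E. Looijenga, Geometric structures on the complement of a projective arrangement, \emph{Publ. Math. IH\'ES} 101 (2005), 69--161.

\bibitem{DEPRS} D. Dadush, F. Eisenbrand, R. Pinchasi, T. Rothvoss and N. Singer, Excluding a line minor via design matrices and column number bounds for the circuit imbalance measure, arXiv:2510.20301.

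\bibitem{dB} M. de Borbon, Point-balanced arrangements in the real projective plane and the Hirzebruch property, arXiv:2610.09826.

\bibitem{dBP1} M. de Borbon and D. Panov, A Miyaoka--Yau inequality for hyperplane arrangements in $\bC\bP^n$, arXiv:2411.09573.

\bibitem{dBP2} M. de Borbon and D. Panov, The Hirzebruch quadratic form of a hyperplane arrangement and flat logarithmic connections, arXiv:2601.15430.

\bibitem{GNW} J. Geelen, P. Nelson and Z. Walsh, Excluding a line from $\bC$-representable matroids, arXiv:2101.12000.

\bibitem{Hir} F. Hirzebruch, Algebraic surfaces with extreme Chern numbers, \emph{Russian Math. Surveys} 40 (1985), 135--145.

\bibitem{KST} T. K\H{o}v\'ari, V. T. S\'os and P. Tur\'an, On a problem of K. Zarankiewicz, \emph{Colloq. Math.} 3 (1954), 50--57.

\bibitem{KL} M. E. Kroeker and B. Lund, Ordinary lines, point degrees, and matroid density, arXiv:2610.21415.

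\bibitem{LT} G. I. Lehrer and D. E. Taylor, \emph{Unitary Reflection Groups}, Cambridge University Press, 2009.

\bibitem{OT} P. Orlik and H. Terao, \emph{Arrangements of Hyperplanes}, Springer, 1992.

\bibitem{Oxley} J. Oxley, \emph{Matroid Theory}, second edition, Oxford University Press, 2011.

\bibitem{Pan} D. Panov, Real line arrangements with the Hirzebruch property, \emph{Geom. Topol.} 22 (2018), 2697--2711.

\end{thebibliography}

\end{document}
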